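\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\scriptT}{\mathcal{T}}
\newcommand{\scriptQ}{\mathcal{Q}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mnr}[1]{\left\langle #1\right\rangle}

\begin{document}
\title[Euclidean Averages Over Smooth Hypersurfaces in $\R^n$]{Near Optimal $L^p\rightarrow L^q$ Estimates for Euclidean Averages Over All Smooth Hypersurfaces in $\R^n$}
\author{Claude}
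\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to its boundary, the range of $(p,q)$ for which the local average over an arbitrary smooth hypersurface in $\R^n$ maps $L^p$ to $L^q$. In every dimension, and also in every codimension, it suffices to test the operator on parallelepipeds. On the line of duality, Oberlin's affine curvature condition is sufficient up to the endpoint. Examples in $\R^4$ and $\R^5$ show that the boundary cannot be included.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Introduction}

This article concerns the $L^p\rightarrow L^q$ bounds for
\begin{equation}\label{intro}
\scriptT f(x):=\int_{[-1,1]^{n-1}}f(x'-t,x_n-\varphi(t))\,dt,\qquad x=(x',x_n)\in\R^n.
\end{equation}
We characterize their range, up to its boundary, for every $n$ and every $C^\infty$ function $\varphi$. No homogeneity, convexity, analyticity or curvature is assumed.

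For polynomial $\varphi$ and the affine surface measure, the sharp estimates are due to Oberlin \cite{Obe} and Gressman \cite{Gre1}, and do not depend on $\varphi$. For the Euclidean measure in \eqref{intro} they depend on $\varphi$ in a delicate way. When $n=3$ and $\varphi$ is a mixed homogeneous polynomial, Schwend \cite{Sch}, completing work of Dendrinos and Zimmermann \cite{DZ}, showed that $\scriptT$ is of restricted weak type exactly on a closed polygon, which he computed. Greenblatt \cite{Grb} has further results for analytic surfaces in $\R^3$. In higher dimensions, Ferreyra, Godoy and Urciuolo \cite{FGU} treated sums of powers, and Iosevich, Sawyer and Seeger \cite{ISS} treated convex hypersurfaces of finite type. For algebraic hypersurfaces, Gressman \cite{Gre3} characterized boundedness on the single line $q=np$ by a testing condition. For averages over curves, the whole range is known up to its boundary by the work of Tao and Wright \cite{TW}. We know of no published result of that generality for hypersurfaces.

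The codimension plays no role in our proof. So let $\gamma:\R^k\rightarrow\R^n$ be any $C^\infty$ map, let $\mu$ be the image under $\gamma$ of Lebesgue measure on $[-1,1]^k$, and put $\scriptT f:=f*\mu$. The choice $\gamma(t)=(t,\varphi(t))$ gives \eqref{intro}. The operator is always bounded when $p=q$ and never when $p>q$.

\begin{definition}
A \emph{parallelepiped} is a set $R=A[-1,1]^n$ with $A\in GL_n(\R)$. For $1\leq r\leq\infty$ and a finite positive measure $K$, set
$$
M_r(K,R):=|R|^{-\frac1r}\norm{K*\chi_R}_{r}\approx\Big(\sum_{R'}K(R')^r\Big)^{\frac1r},
$$
where $R'$ runs over a tiling of $\R^n$ by translates of $R$. Define
$$
\alpha(r):=\sup\Big\{\alpha\geq0:\ \sup_R|R|^{-\alpha}M_r(\mu,R)<\infty\Big\}.
$$
\end{definition}

\begin{theorem}\label{Main}
Let $\gamma$ be $C^\infty$, let $1\leq p<q\leq\infty$, and let $r=\min(q,p')$. Then $\scriptT$ is bounded from $L^p(\R^n)$ to $L^q(\R^n)$ if
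$$
\tfrac1q>\tfrac1p-\alpha(r),
$$
and $\scriptT$ is not of restricted weak type $(p,q)$ if $\frac1q<\frac1p-\alpha(r)$.
\end{theorem}

The number $\alpha(\infty)$ is the critical exponent in Oberlin's affine curvature condition, which asks that $\mu(R)\lesssim|R|^\alpha$ for all convex bodies $R$. Oberlin observed that this condition is necessary for convolution estimates; see \cite{Obe,Gre2}. Our second theorem is the converse.

\begin{theorem}\label{Dual}
Let $\gamma$ be $C^\infty$. Then $\scriptT$ is bounded from $L^p$ to $L^{p'}$ whenever $0<\frac1p-\frac1{p'}<\alpha(\infty)$. The supremum of $\frac1p-\frac1q$, over all $(p,q)$ for which $\scriptT$ is bounded, equals $\alpha(\infty)$.
\end{theorem}

Two features of the range found in \cite{Sch} persist in all dimensions.

\begin{corollary}\label{Polygon}
If $\gamma$ is real-analytic, then for $1\leq r<\infty$, $\alpha(r)$ is the minimum of finitely many affine functions of $\frac1r$. Thus the range is, up to its boundary, a polygon.
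\end{corollary}

\begin{corollary}\label{Scaling}
In \eqref{intro}, suppose that $\varphi(\sigma^{\kappa_1}t_1,\dots,\sigma^{\kappa_{n-1}}t_{n-1})=\sigma\varphi(t)$ for all $\sigma>0$, where $\kappa_i>0$, and let $d_h:=1/\sum\kappa_i$. Let $\alpha_0(r)$ be the exponent of the part of $\mu$ lying over the complement of $\prod[-2^{-\kappa_i},2^{-\kappa_i}]$. Then $\scriptT$ is of strong type $(p,q)$ at every point of the scaling line $\frac1q=\frac1p-\frac1{d_h+1}$ at which $\frac1{d_h+1}<\alpha_0(\min(q,p'))$.
\end{corollary}

It is natural to hope that the range of restricted weak type estimates is always closed, as it is in \cite{Sch}. Failing that, one might hope that testing on parallelepipeds decides the boundary points. Both statements are false.

\begin{theorem}\label{Boundary}
Let $p=\frac{24}{13}$, so that $\frac1p-\frac1{p'}=\frac1{12}$.
\begin{enumerate}
\item For $n=4$ and the mixed homogeneous polynomial
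$$\varphi(t)=(t_2-t_1^2)^{12}(t_3-t_1^3)^{12},$$
the operator \eqref{intro} maps $L^s$ to $L^{s'}$ for $p<s\leq2$, but is not of restricted weak type $(p,p')$.
\item For $n=5$ there is a $C^\infty$ function $\varphi$ such that $\norm{\scriptT\chi_R}_{p'}\lesssim|R|^{1/p}$ for all parallelepipeds $R$, but $\scriptT$ is not of restricted weak type $(p,p')$.
\end{enumerate}
\end{theorem}

\begin{remark}
In the notation of \cite{Sch}, the nontrivial necessary conditions there come from boxes of dimensions
$$
\epsilon\times\epsilon\times\epsilon,\quad \epsilon^{\kappa_1}\times\epsilon^{\kappa_2}\times\epsilon,\quad 1\times\epsilon\times\epsilon^\nu,\quad \epsilon^A\times\epsilon\times\epsilon^A,\quad \epsilon\times\epsilon\times\epsilon^N,\quad 1\times1\times\epsilon^N.
$$
Theorem \ref{Main} says that, off the boundary, no obstruction of any other kind ever occurs.
\end{remark}

\begin{remark}
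We do not settle whether testing on parallelepipeds decides the boundary points when $\varphi$ is real-analytic. In particular, apart from Corollary \ref{Scaling}, we do not recover the boundary estimates that \cite{Sch} proves in $\R^3$.
\end{remark}

\section{Reformulation}\label{S:Reformulation}

Theorems \ref{Main} and \ref{Dual} will be deduced from a uniform statement about semialgebraic kernels. Fix exponents with
\begin{equation}\label{exponents}
1<p<q\leq p',\qquad\text{and either } r=q,\ \text{ or } q=p' \text{ and } r=\infty.
\end{equation}
Write $a:=1-\frac1q$ and $b:=\frac1p$, so that $0<a\leq b<1$ and $a+b>1$. The \emph{testing constant} of $K$ is
$$
\Lambda(K):=\sup_R|R|^{1-a-b}M_r(K,R).
$$
When $r=q$, this is $\sup_R\norm{K*\chi_R}_q/\norm{\chi_R}_p$. For $Z\subset\R^d$, let $Z^\delta:=Z+[-\delta,\delta]^d$.

\begin{theorem}\label{Alt}
Assume \eqref{exponents}, and let $D\geq1$ and $\epsilon>0$. There are $C,\delta_0>0$ such that, for $0<\delta<\delta_0$ and every semialgebraic set $Z\subset[-D,D]^n$ of complexity at most $D$,
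$$
\norm{f*\chi_Z}_q\leq C\delta^{-\epsilon}\Lambda(\chi_{Z^\delta})\norm{f}_p.
$$
\end{theorem}

This may be compared with Lieb's theorem \cite{Lie} that Gaussian kernels have Gaussian maximizers.

\section{Overview}\label{S:Overview}

We must bound the quotient $|\Omega|/(|\pi_1\Omega|^a|\pi_2\Omega|^b)$ for sets $\Omega$ of pairs $(x,y)$ with $x-y\in Z$, where $\pi_1(x,y)=x$ and $\pi_2(x,y)=y$. We replace $\Omega$ by simpler sets, losing only small powers of $\delta$ in this quotient.

First we make $\Omega$ semialgebraic. For $0<\theta\leq1$, consider a semialgebraic set $P_\theta$ which nearly maximizes $|\Omega\cap P_\theta|/|P_\theta|^\theta$. For a single small $\theta$, such a choice is familiar from \cite{TW}. We let $\theta$ increase to $1$, and in between we refine $\Omega$ as in Christ's method \cite{Chr}. The quotient of $\Omega$ is then essentially at most the geometric mean of the quotients of the $P_\theta$. The Yomdin--Gromov lemma, which Katz and Rogers \cite{KR} used for a similar purpose, converts the best $P_\theta$ into a polynomial image of a cube.

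The main step uses translation invariance. Suppose that $\Omega$ is essentially invariant under $(x,y)\mapsto(x+g,y+g)$ for $g$ in a parallelepiped $G$. If the fibers of $x-y$ in $\Omega$ are no larger than $G$, then testing on $G$ controls the quotient. Otherwise there is a long vector tangent to these fibers, and translation by it acts on $\Omega$ like a shear. The model is a thin neighborhood of the parabola $(s,s^2)$, which is tilted by a horizontal translation. The set $\Omega$ and its shear have the same quotient. Halfway between them there is a third set of the same volume, whose projections are no larger by a convexity property of determinants. This set is invariant under a much larger parallelepiped than $G$, so the process stops after boundedly many steps.

\section{Outline}\label{S:Outline}

Section \ref{S:Algebraic} collects the algebraic tools, and Section \ref{S:Necessary} proves the negative half of Theorem \ref{Main}. The reduction to polynomial images of a cube is in Section \ref{S:Refinements}, and the shearing argument is in Section \ref{S:Straightening}. In Section \ref{S:Conclusion} we prove Theorem \ref{Alt} and deduce Theorems \ref{Main} and \ref{Dual}. The two corollaries are proved in Section \ref{S:Scaling}, and Theorem \ref{Boundary} in Section \ref{S:Boundary}.

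\section{Notation}\label{S:Notation}

Implicit constants in $\lesssim$, $\approx$ and $O(\cdot)$, and the word ``bounded'', may depend on the dimensions, the exponents, $\gamma$, and fixed parameters such as $D,\epsilon,\eta$. They never depend on $\delta$, which is assumed small in terms of these. Distances are measured in the sup norm. We abbreviate restricted weak type to rwt.

A semialgebraic set has complexity at most $D$ if it is a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$. We use two standard facts \cite{BCR}. A set defined by a fixed first-order formula from sets of bounded complexity has bounded complexity. A set of bounded complexity has boundedly many connected components.

A \emph{grid cube} in $\R^d$ is a set $\delta(m+[0,1)^d)$ with $m\in\Z^d$. We write $[S]$ for the family of grid cubes meeting $S$, and $N(S):=\#[S]\approx\delta^{-d}|S^\delta|$. The projections $\pi_1,\pi_2$ also act on grid cubes of $\R^{2n}$, and we say that a cube $Q$ lies \emph{over} $\pi_iQ$.

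Let $U:=[-1,1]^{2n}$, and let $\D(u,c)\subset\mathbb C^{2n}$ be the polydisc with center $u$ and radius $c$. For matrices $M_1,\dots,M_l$ with $m$ rows, $\mnr{M_1,\dots,M_l}$ is the largest modulus of a determinant formed from $m$ of their columns. Thus $\mnr{M,\Id}$ is the largest modulus of a minor of $M$ of any size, the empty minor being $1$. By multilinearity,
\begin{equation}\label{CB}
\mnr{MB}\lesssim\mnr{M}\qquad\text{if $B$ has bounded entries.}
\end{equation}

\section{Algebraic Lemmas}\label{S:Algebraic}

Volume is not a semialgebraic function of parameters, so we use a substitute. For a bounded semialgebraic set $E\subset\R^d$, define $v(E):=|E|$ if $d=1$, and recursively
$$
v(E):=\sup_{\lambda>0}\lambda\,v(E(\lambda)),\qquad E(\lambda):=\{u\in\R^{d-1}:|\{s:(u,s)\in E\}|\geq\lambda\}.
$$

\begin{lemma}\label{volume}
If the sets $E_z\subset[-D,D]^d$ are the fibers of a set of bounded complexity, then $z\mapsto v(E_z)$ is semialgebraic of bounded complexity. For each $\eta\in(0,1)$,
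$$
v(E_z)\leq|E_z|\lesssim v(E_z)^{1-\eta}.
$$
\end{lemma}

\begin{proof}
A one-dimensional fiber is a union of boundedly many intervals, so its length is given by a first-order formula. The first claim follows by induction on $d$. So do the inequalities, because $|E|\geq\lambda|E(\lambda)|$ and
\[
|E|=\int_0^{2D}|E(\lambda)|\,d\lambda\lesssim\int_0^{2D}(v(E)/\lambda)^{1-\eta}\,d\lambda.\qedhere
\]
\end{proof}

For $P\subset\R^{2n}$, let $d_i(P)$ be the largest number of cubes of $[P]$ with the same image under $\pi_i$.

\begin{lemma}\label{regular}
Let $\eta>0$. A set $S\subset[-D,D]^{2n}$ of bounded complexity is a union of boundedly many sets $P$ of bounded complexity, each satisfying
$$
d_i(P)N(\pi_iP)\lesssim\delta^{-\eta}N(S),\qquad i=1,2.
$$
\end{lemma}

\begin{proof}
For $x\in\pi_1S$, let $E_x:=\big(\pi_2\{(x',y)\in S:|x'-x|\leq\delta\}\big)^\delta$, so that $\delta^n\leq|E_x|\lesssim1$. By Lemma \ref{volume}, sorting by the size of $v(E_x)$ divides $S$ into boundedly many pieces of bounded complexity, on each of which $|E_x|$ varies by a factor $O(\delta^{-\eta})$. Divide $S$ in the same way with $x$ and $y$ interchanged, and let $P$ be a nonempty piece of the common refinement.

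Let $Q$ be a grid cube containing a point $x\in\pi_1P$. At most $O(\delta^{-n}|E_x|)$ cubes of $[P]$ lie over $Q$, while $\gtrsim\delta^{-n}|E_x|$ cubes of $[S]$ lie over $Q$ and its neighbors. The latter number is therefore $\gtrsim\delta^\eta d_1(P)$. Summing over $Q\in[\pi_1P]$ proves the case $i=1$, and the case $i=2$ is symmetric.
\end{proof}

\begin{lemma}\label{generic}
Given a bounded number of real rational functions on $\R^{2n}$ of bounded degree, there are $u_0\in\frac12U$ and $c\in(0,\frac12)$ with $c\gtrsim1$ such that the following holds. Each of the functions $f$ is holomorphic on $\D(u_0,c)$ and satisfies $|f-f(u_0)|\leq\frac12|f(u_0)|$ there. If $f$ is a polynomial, then $|f(u_0)|\approx\sup_U|f|$.
\end{lemma}

\begin{proof}
Normalize all nonzero numerators and denominators to have supremum $1$ on $U$. By compactness, their product has modulus $\gtrsim1$ at some $u_0\in\frac12U$, and hence so does each factor. The gradients of the factors are bounded on $\D(0,1)$.
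\end{proof}

We call such a point $u_0$ \emph{generic} for the given functions. The next lemma says that a map whose image fills about $J$ unit cubes is affine, up to bounded errors, on a set of measure $J^{-1/2}$.

\begin{lemma}\label{flatten}
Let $F:\R^{2n}\rightarrow\R^n$ be a rational map of bounded degree. Let $u_0$ be generic for the components of $F$ and all minors of $DF$, and put $J:=\mnr{DF(u_0),\Id}$. There are numbers $\lambda_1,\dots,\lambda_{2n}$ and an injective holomorphic map $\Theta:\D(0,2)\rightarrow\D(u_0,\frac c4)$, real at real points and with $\Theta(0)=u_0$, such that:
\begin{enumerate}
\item $(1+|DF(u_0)|)^{-1/2}\lesssim\lambda_j\leq1$ and $\prod\lambda_j\approx J^{-1/2}$;
\item $D\Theta(w)=B(w)\,\mathrm{diag}(\lambda_j)$, where $B$ and $B^{-1}$ are bounded;
\item $|\partial_j(F\circ\Theta)|\lesssim\lambda_j^{-1}$;
\item $D(F\circ\Theta)=L+O(1)$, where $L:=D(F\circ\Theta)(0)$, and $\mnr{L,\Id}\approx J^{1/2}$.
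\end{enumerate}
Moreover, $F$ maps a real ball about $u_0$ of radius $\gtrsim1$ into a union of $O(J)$ unit cubes.
\end{lemma}

\begin{proof}
The rank $s$ of $DF$ is constant on $\D(u_0,c)$. Perform Gaussian elimination on $DF(u_0)$, always taking the largest remaining entry as the pivot. After permuting coordinates, the leading principal minors $\Delta_0=1,\Delta_1,\dots,\Delta_s$ are nonzero, and at $u_0$ the minor $\Delta_j$ is largest among the $j\times j$ minors containing the first $j-1$ rows and columns. Let $\sigma_j:=|\Delta_j/\Delta_{j-1}|(u_0)$ for $j\leq s$, and $\sigma_j:=0$ for $j>s$. Put $j':=\min(j-1,s)$.

For $j\leq s$, the entries left after $j-1$ elimination steps are the minors just mentioned, divided by $\Delta_{j-1}$. After $s$ steps they vanish. So, at every point of $\D(u_0,c)$,
\begin{equation}\label{schur}
|DF\,e|\lesssim\sigma_j|e|\qquad\text{whenever }DF_1e=\dots=DF_{j'}e=0.
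\end{equation}
Let $V_j=\partial_j+\sum_{i\leq j'}c_{ij}\partial_i$ be the vector field annihilating $F_1,\dots,F_{j'}$. Each pivot dominates its row, so back substitution gives $c_{ij}(u_0)=O(1)$. The $c_{ij}$ are ratios of minors, so they are bounded on all of $\D(u_0,c)$. For $j\leq s$ we have $|V_jF_j(u_0)|=\sigma_j$, and in particular $\sigma_j\lesssim|DF(u_0)|$.

Compose the flows of these fields:
$$
\Psi(w):=e^{w_{2n}V_{2n}}\circ\dots\circ e^{w_1V_1}(u_0).
$$
The matrix $D\Psi(0)$ is bounded and triangular with unit diagonal. Hence, for some $c_1\gtrsim1$, $\Psi$ maps $\D(0,4c_1)$ injectively into $\D(u_0,\frac c4)$, with $D\Psi$ and $(D\Psi)^{-1}$ bounded. For $i\leq s$, the function $F_i\circ\Psi$ depends only on $w_1,\dots,w_i$. By \eqref{schur}, and then by Cauchy's estimate on $\D(0,2c_1)$,
\begin{equation}\label{triangular}
|\partial_j(F\circ\Psi)|\lesssim\sigma_j,\qquad|\partial_i\partial_j(F\circ\Psi)|\lesssim\min(\sigma_i,\sigma_j).
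\end{equation}
The leading $s\times s$ block of $D(F\circ\Psi)(0)$ is triangular with diagonal entries $\pm\sigma_j$. So for any positive numbers $\lambda_j$,
\begin{equation}\label{product}
\mnr{D(F\circ\Psi)(0)\,\mathrm{diag}(\lambda_j),\Id}\approx\prod(1+\lambda_j\sigma_j).
\end{equation}
Here the upper bound follows from \eqref{triangular}, and the lower bound from the principal minor on the indices with $\lambda_j\sigma_j\geq1$. In particular $J\approx\prod(1+\sigma_j)$.

Now take $\lambda_j:=(1+\sigma_j)^{-1/2}$ and $\Theta(w):=\Psi(c_1\lambda_1w_1,\dots,c_1\lambda_{2n}w_{2n})$. Properties (1)--(3) are immediate. Since $\lambda_i\lambda_j\min(\sigma_i,\sigma_j)\leq1$, the second derivatives of $F\circ\Theta$ are bounded, and with \eqref{product} this gives (4).

Finally, $\Psi(c_1U)$ contains a ball about $u_0$ of radius $\gtrsim1$. Cut $c_1U$ into $O(J)$ boxes with sides at most $(1+\sigma_j)^{-1}$. By \eqref{triangular}, $F\circ\Psi$ varies by $O(1)$ on each of them.
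\end{proof}

\section{Necessary Conditions}\label{S:Necessary}

The inclusions between $\ell^r$ spaces show that $\alpha(r)$ is nondecreasing in $r$. By H\"older's inequality it is a concave function of $\frac1r$, so it is continuous for $1<r<\infty$. For a small cube $R$ we have $\norm{\mu*\chi_R}_r\gtrsim\norm{\mu*\chi_R}_1\approx|R|$, and therefore
\begin{equation}\label{trivial}
\alpha(r)\leq1-\tfrac1r.
\end{equation}

Suppose that $\scriptT$ is of rwt $(p,q)$, with $p<q$. By duality and reflection it is also of rwt $(q',p')$, so we may assume $q\leq p'$. Interpolating the bounds $\norm{\mu*\chi_R}_{L^{q,\infty}}\lesssim|R|^{1/p}$ and $\norm{\mu*\chi_R}_1\lesssim|R|$ gives, for $1<s<q$,
$$
M_s(\mu,R)\lesssim|R|^{\theta(\frac1p-\frac1q)},\qquad\theta=\tfrac{1-1/s}{1-1/q}.
$$
Thus $\alpha(q)\geq\alpha(s)\geq\theta(\frac1p-\frac1q)$. Letting $s\rightarrow q$ gives $\frac1p-\frac1q\leq\alpha(q)\leq\alpha(\infty)$. This proves the negative half of Theorem \ref{Main}, and the upper bound for the supremum in Theorem \ref{Dual}.

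\section{Application of the Method of Refinements}\label{S:Refinements}

\begin{proposition}\label{refine}
Let $\epsilon>0$, let $P_0\subset[-D,D]^{2n}$ have complexity at most $D$, and let $\Omega\subset[P_0]$ be nonempty. Then there is a nonempty set $P\subset P_0$ of bounded complexity with
$$
\frac{\#\Omega}{(\#\pi_1\Omega)^a(\#\pi_2\Omega)^b}\leq\delta^{-\epsilon}\frac{N(P)}{N(\pi_1P)^aN(\pi_2P)^b}.
$$
\end{proposition}

\begin{proof}
Suppose not. Then for each $\nu\in\N$ there are $\delta<\frac1{2\nu}$, $P_0$ and $\Omega$ for which the inequality fails for all $P$ of complexity at most $\nu$. From now on every object is a sequence indexed by $\nu$. Call a sequence of nonempty sets $S\subset P_0$ \emph{tame} if its complexity is bounded in $\nu$.

Fix a nonprincipal ultrafilter on $\N$. For a sequence of families $\Gamma$ of grid cubes, let $\ell(\Gamma)$ be the limit of $\log\#\Gamma/\log\frac1\delta$ along the ultrafilter. For a sequence of sets, let $\ell(S):=\ell([S])$. These limits lie in $[0,2n]$ for the nonempty families below. By assumption, every tame $P$ satisfies
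\begin{equation}\label{contra}
\ell(P)-a\ell(\pi_1P)-b\ell(\pi_2P)\leq\ell(\Omega)-a\ell(\pi_1\Omega)-b\ell(\pi_2\Omega)-\epsilon.
\end{equation}

Fix a large integer $m$ and then a small $\eta>0$, and put $\theta_j:=j/m$. Starting from $\Omega_0:=\Omega$, we construct tame sets $P_j$ and nonempty families $\Omega_j\subset[P_j]$.

Given $\Omega_j$, delete, for $i=1,2$, each fiber of $\pi_i:\Omega_j\rightarrow\pi_i\Omega_j$ with fewer than $\#\Omega_j/(4\#\pi_i\Omega_j)$ elements. The remaining family $\Omega_j'$ contains at least half of $\Omega_j$.

For $1\leq j\leq m$, choose a tame $S_j$ at which the quantity
\begin{equation}\label{functional}
\ell(\Omega_{j-1}'\cap[S])-\theta_j\ell(S)
\end{equation}
is within $\eta$ of its supremum over all tame $S$. Decompose $S_j$ by Lemma \ref{regular}. Let $P_j$ be the piece meeting the most cubes of $\Omega_{j-1}'$, and set $\Omega_j:=\Omega_{j-1}'\cap[P_j]$. Replacing $S_j$ by $P_j$ does not change the first term of \eqref{functional}. Hence $P_j$ is also within $\eta$ of the supremum, and $\ell(S_j)\leq\ell(P_j)+m\eta$. Lastly, let $\Omega_{m+1}$ consist of one cube of $\Omega_m'$, and let $P_{m+1}$ be one point of $P_0$ in that cube.

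Write
$$
\omega_j:=\ell(\Omega_j),\qquad\omega_j^i:=\ell(\pi_i\Omega_j),\qquad s_j:=\ell(P_j),\qquad s_j^i:=\ell(\pi_iP_j).
$$
Comparing $P_j$ with the competitor $S=P_{j-1}$ in \eqref{functional} gives
$$
\omega_{j-1}-\omega_j\leq\theta_j(s_{j-1}-s_j)+\eta.
$$
Sum this over $1\leq j\leq m$, and use $\omega_m\leq s_m$, to get
\begin{equation}\label{upper}
\omega_0\leq\frac1m\sum_{j=0}^{m-1}s_j+m\eta\leq\frac1m\sum_{j=1}^ms_j+\frac{2n}m+m\eta.
\end{equation}

To bound the projections from below, fix $i$ and $1\leq j\leq m$, and use the tame competitor
$$
S:=P_j\cap\pi_i^{-1}\big((\pi_iP_{j+1})^\delta\big).
$$
We have $N(S)\lesssim d_i(P_j)N(\pi_iP_{j+1})$, so Lemma \ref{regular} gives
$$
\ell(S)\leq s_j-s_j^i+s_{j+1}^i+(m+1)\eta.
$$
Every cube of $\Omega_j$ lying over a cube of $\pi_i\Omega_{j+1}$ meets $S$. Since $\Omega_{j+1}\subset\Omega_j'$, there are at least $\#\pi_i\Omega_{j+1}\cdot\#\Omega_j/(4\#\pi_i\Omega_j)$ such cubes. Thus
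$$
\ell(\Omega_{j-1}'\cap[S])\geq\omega_j-\omega_j^i+\omega_{j+1}^i.
$$
On the other hand, \eqref{functional} is at most $\omega_j-\theta_js_j+\eta$. Combining these three inequalities,
$$
\omega_j^i-\omega_{j+1}^i\geq\theta_j(s_j^i-s_{j+1}^i)-(m+2)\eta.
$$
Sum over $1\leq j\leq m$, and use $\omega_{m+1}^i=s_{m+1}^i=0$, to get
\begin{equation}\label{lower}
\omega_0^i\geq\omega_1^i\geq\frac1m\sum_{j=1}^ms_j^i-m(m+2)\eta.
\end{equation}
For large $m$ and small $\eta$, \eqref{upper} and \eqref{lower} contradict the average of \eqref{contra} over $P=P_1,\dots,P_m$.
\end{proof}

Next we pass from semialgebraic sets to polynomial maps.

\begin{definition}
A \emph{configuration} is a pair $(\Phi,A)$, where $\Phi=(x,y):U\rightarrow\R^n\times\R^n$ is a polynomial map and $A\in GL_n(\R)$. We write $z:=x-y$ and $G:=A[-1,1]^n$, and define
$$
I:=\sup_U\mnr{\begin{pmatrix}Dz&0\\Dy&A\end{pmatrix}},\qquad X:=\sup_U\mnr{Dx,A},\qquad Y:=\sup_U\mnr{Dy,A}.
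$$
The \emph{quotient} of the configuration is $\scriptQ(\Phi,A):=I/(X^aY^b)$.
\end{definition}

One should think of $I$, $X$ and $Y$ as the volumes of the set $\{\Phi(u)+(g,g):u\in U,\ g\in G\}$ and of its two projections.

\begin{proposition}\label{cube}
Let $\epsilon\in(0,1)$, and let $P\subset[-D,D]^{2n}$ be nonempty and of bounded complexity. There is a polynomial map $\Phi$ of bounded degree with $\Phi(U)\subset P^{2\delta}$ and
$$
\frac{|P^\delta|}{|\pi_1P^\delta|^a|\pi_2P^\delta|^b}\lesssim\delta^{-\epsilon}\scriptQ(\Phi,\delta^n\Id).
$$
\end{proposition}

\begin{proof}
We use the Yomdin--Gromov lemma in the form of \cite[Theorem 1]{BN}. For each $l$, a $d$-dimensional set of bounded complexity in a bounded cube is the union of the images of boundedly many maps on $(0,1)^d$, each semialgebraic of bounded complexity and of bounded $C^l$ norm.

Apply this to $P^\delta$, with $\eta:=\frac\epsilon{2n}$ and $l>4n/\eta$. Cut $(0,1)^{2n}$ into cubes of side about $\delta^\eta$, and rescale each to $U$. One of the resulting maps $\phi$ satisfies
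$$
\int_U|\det D\phi|\gtrsim\delta^\epsilon|P^\delta|\geq\delta^{2n+\epsilon}.
$$
Its Taylor polynomial $\Phi$ of degree $l-1$ at $0$ obeys $\norm{\Phi-\phi}_{C^1}\leq\delta^{4n}$. Hence $\Phi(U)\subset P^{2\delta}$ and $I\geq\sup_U|\det D\Phi|\gtrsim\delta^\epsilon|P^\delta|$.

Restrict $\pi_1\phi$ to an $n$-dimensional coordinate slice of $U$. Nondegenerate preimages of a point are isolated, so there are boundedly many of them. By the area formula and Fubini's theorem, each $n\times n$ minor of $D(\pi_1\phi)$ has $L^1(U)$ norm $O(|\pi_1P^\delta|)$. Since $|\pi_1P^\delta|\geq\delta^n$, the same holds for the $n\times n$ minors of $Dx$. These are polynomials of bounded degree, so their suprema obey the same bound. A determinant involving a column of $\delta^n\Id$ is $O(\delta^n)$. Thus $X\lesssim|\pi_1P^\delta|$, and likewise $Y\lesssim|\pi_2P^\delta|$.
\end{proof}

\section{Straightening a Configuration}\label{S:Straightening}

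\begin{proposition}\label{straighten}
Assume \eqref{exponents}, and let $\epsilon>0$. If $\Phi$ is a polynomial map of bounded degree which is bounded on $U$, then
$$
\scriptQ(\Phi,\delta^n\Id)\lesssim\delta^{-\epsilon}\Lambda(\chi_{z(U)^\delta}).
$$
\end{proposition}

Applying $A^{-1}$ to $x$ and $y$ turns a configuration into one with $A=\Id$. It divides $I$ by $|\det A|^2$, and $X$ and $Y$ by $|\det A|$. We call these \emph{normalized coordinates}. In them, for $S\subset\{1,\dots,n\}$, let $y_S:=(y_i)_{i\in S}$, and put
$$
I_j:=\max_{\#S=j}\ \sup_U\mnr{D(z,y_S)},\qquad0\leq j\leq n.
$$
Then $I=\max_jI_j$ in normalized coordinates. We may assume $I>0$.

Fix a large $K\geq2$ and then a small $\eta>0$. The least $j$ maximizing $I_j\rho^{-j}$ is a nonincreasing function of $\rho$ with at most $n+1$ values. So there is a number $\rho=\delta^{-\eta K^i}$, with $0\leq i\leq n$, such that this function takes the same value $m$ at $\rho$ and at $\rho^K$. In normalized coordinates, therefore,
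\begin{equation}\label{gap}
I\leq\rho^nI_m,\qquad\text{and}\qquad I_{m-1}\leq\rho^{-K}I_m\ \text{ if }m\geq1.
\end{equation}
The next two lemmas treat the cases $m=0$ and $m\geq1$. In both, $\Phi$ has bounded degree.

\begin{lemma}\label{terminal}
If $m=0$, then $\scriptQ(\Phi,A)\lesssim\rho^n\Lambda(\chi_{z(U)})$.
\end{lemma}

\begin{proof}
Passing to normalized coordinates divides both sides by $|\det A|^{2-a-b}$, so assume $A=\Id$. Apply Lemma \ref{flatten} to $F=z$, with $J=\mnr{Dz(u_0),\Id}$.

For real matrices, $\mnr{M,\Id}^2\approx\det(\Id+MM^T)$. For positive semidefinite matrices,
$$\det(\Id+B_1+B_2)\leq\det(\Id+B_1)\det(\Id+B_2).$$
Hence $J\lesssim\mnr{Dx(u_0),Dy(u_0),\Id}\lesssim XY$. Since $Y\geq1$ and $a\leq b$, it follows that
\begin{equation}\label{terminalbound}
\scriptQ(\Phi,\Id)\lesssim\rho^nI_0J^{-a}.
\end{equation}

Some $n\times n$ minor of $Dz$ has modulus $\approx I_0$ throughout $\D(u_0,c)$. On slices parallel to the corresponding $n$ coordinates, $z$ has bounded multiplicity there. So Fubini's theorem and the area formula give
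\begin{equation}\label{image}
|z(E)|\gtrsim I_0|E|\qquad\text{for compact }E\subset\D(u_0,c)\cap\R^{2n}.
\end{equation}

Suppose that $r=q$. Let $W$ be the image under $z$ of the ball in the last assertion of Lemma \ref{flatten}. Then $|W|\gtrsim I_0$ and $|W+G|\lesssim J$. By H\"older's inequality,
$$
I_0\lesssim\int_{W+G}\chi_W*\chi_G\leq|W+G|^a\norm{\chi_W*\chi_G}_q\lesssim J^a\Lambda(\chi_{z(U)}).
$$

Suppose instead that $r=\infty$, so that $a=b>\frac12$. Let $W:=z(\Theta(U))$. By \eqref{image}, $|W|\gtrsim I_0J^{-1/2}$. By Lemma \ref{flatten}(4), $W$ lies in a translate of a parallelepiped of volume $O(J^{1/2})$. Thus
$$
I_0J^{-\frac12}\lesssim J^{\frac12(2a-1)}\Lambda(\chi_{z(U)}).
$$
In both cases, \eqref{terminalbound} finishes the proof.
\end{proof}

\begin{lemma}\label{step}
Suppose that $m\geq1$, that $\Phi$ is bounded on $U$, and that $G\supset[-\delta^n,\delta^n]^n$. Put $T:=\rho^{K/2}$. Then there is a configuration $(\Phi',A')$ of bounded degree with $\Phi'(U)\subset\Phi(U)^{\delta^2}$, with $G'\supset G$, and with
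$$
I'\gtrsim\rho^{-3n}I,\qquad X'\lesssim X,\qquad Y'\lesssim Y,\qquad|G'|\gtrsim T|G|.
$$
\end{lemma}

\begin{proof}
We use normalized coordinates until the last step.

\smallskip
\emph{Step 1: a shear.} Let $\Delta$ be a minor of $D(z,y_S)$, with $\#S=m$, whose supremum on $U$ is $I_m$. We may assume $1\in S$. Let $V$ be the rational vector field, involving only the $n+m$ variables that index the columns of $\Delta$, for which
$$
Vz=0,\qquad Vy_1=1,\qquad Vy_i=0\quad(i\in S\setminus\{1\}).
$$
Put $h:=Vx=Vy$ and $F:=Th$. Choose $u_0$ generic for $\Delta$, the components of $F$, and the minors of $DF$.

By Cramer's rule, the components of $\Delta V$ are, up to sign, minors counted in $I_{m-1}$. The nonzero components of $\Delta h$ are, up to sign, minors counted in $I_m$. So \eqref{gap} gives
\begin{equation}\label{Vh}
|V|\lesssim T^{-2},\qquad|h|\lesssim1\qquad\text{on }\D(u_0,c).
\end{equation}
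Thus, for times up to $T$, the flow of $V$ moves the points of $\D(u_0,\frac c2)$ by $O(T^{-1})$. By Cauchy's estimate for $Dh$,
$$
x(e^{TV}u)-x(u)-F(u)=\int_0^T\big(h(e^{\tau V}u)-h(u)\big)\,d\tau=O(1)
$$
on that polydisc. Cauchy's estimate now shows that, on $\D(u_0,\frac c4)$, the matrix $De^{TV}$ is bounded and
$$
Dx(u)+DF(u)=Dx(e^{TV}u)\,De^{TV}(u)+O(1).
$$
If $u$ is real, then $e^{TV}u\in U$. So by \eqref{CB}, at the real points of $\D(u_0,\frac c4)$,
\begin{equation}\label{ends}
\mnr{Dx,\Id}\leq X\qquad\text{and}\qquad\mnr{Dx+DF,\Id}\lesssim X.
\end{equation}

\smallskip
\emph{Step 2: the new parallelepiped.} Take $\Theta$, $\lambda_j$ and $L$ from Lemma \ref{flatten}, applied to $F$. Among the columns of $L$, the columns of $\Id$, and the vector $F(u_0)$, choose $n$ whose determinant has the largest modulus. Let $A'$ be $n$ times the matrix that they form. By Cramer's rule, every vector in the list is a combination of the chosen ones with coefficients in $[-1,1]$. In particular $G'\supset G$. Since $F_1\equiv T$, we also have $|\det A'|\geq T$.

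\smallskip
\emph{Step 3: the projections do not grow.} Fix $w\in U$, and evaluate at $w$ the vectors
$$
\xi_j:=\partial_j(x\circ\Theta),\qquad\xi_j':=\xi_j+\partial_j(F\circ\Theta).
$$
By \eqref{ends} and Lemma \ref{flatten}(2),
\begin{equation}\label{ends2}
\mnr{(\xi_j/\lambda_j)_j,\Id}\lesssim X,\qquad\mnr{(\xi_j'/\lambda_j)_j,\Id}\lesssim X.
\end{equation}
Consider a determinant whose columns are $\xi_j$ for $j\in\mathcal J$, $\xi_j'$ for $j\in\mathcal J'$, and some coordinate vectors. Put
$$\beta:=\prod_{j\in\mathcal J}\lambda_j\Big/\prod_{j\in\mathcal J'}\lambda_j.$$
We have $\xi_j=\lambda_j(\xi_j/\lambda_j)$. By Lemma \ref{flatten}(3), $\xi_j'$ is a combination of $\xi_j/\lambda_j$ and the coordinate vectors with coefficients $O(\lambda_j^{-1})$. So the first bound in \eqref{ends2} shows that the determinant is $O(\beta X)$. Interchanging $\xi$ and $\xi'$, the second bound shows that it is $O(\beta^{-1}X)$. It is therefore $O(X)$, and we have proved
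\begin{equation}\label{midpoint}
\mnr{(\xi_j)_j,(\xi_j')_j,\Id}\lesssim X.
\end{equation}

We claim that each column of $A'$ is a bounded combination of the columns in \eqref{midpoint}. By Lemma \ref{flatten}(4), the $j$th column of $L$ is $\xi_j'-\xi_j+O(1)$, and $F(u_0)=F(\Theta(w))-Lw+O(1)$. It remains to treat $F(\Theta(w))$. Since $F=Dx\,(TV)$,
$$
F(\Theta(w))=\sum_j\lambda_j^{-1}(B^{-1}TV)_j\,\xi_j.
$$
By \eqref{Vh}, $|TV|\lesssim T^{-1}$ and $|DF(u_0)|\lesssim T$. Lemma \ref{flatten}(1) then gives $\lambda_j^{-1}\lesssim T^{1/2}$, so these coefficients are bounded, and the claim follows. Because $Vx=Vy$, the same reasoning applies to $y$ with the same $F$. Thus, on $U$,
\begin{equation}\label{XY}
\mnr{D(x\circ\Theta),A'}\lesssim X,\qquad\mnr{D(y\circ\Theta),A'}\lesssim Y.
\end{equation}

\smallskip
\emph{Step 4: the volume does not shrink.} The components $F_i$ with $i\in S$ are constant, so the corresponding rows of $L$ vanish. Let $\tilde L$ consist of the other rows. Then $\mnr{\tilde L,\Id}=\mnr{L,\Id}\approx J^{1/2}$. By Lemma \ref{flatten}(1) and (2),
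$$
\mnr{D\big((z,y_S)\circ\Theta\big)(0)}\gtrsim I_m\prod_j\lambda_j\approx I_mJ^{-1/2}.
$$
By \eqref{CB}, to bound the next expression from below we may replace $A'$ by the columns of $L$ together with the coordinate vectors $e_i$, $i\notin S$. The matrix is then block triangular, with the rows $(z,y_S)$ as its first block. Hence
\begin{equation}\label{I}
\mnr{\begin{pmatrix}D(z\circ\Theta)(0)&0\\D(y\circ\Theta)(0)&A'\end{pmatrix}}\gtrsim I_mJ^{-\frac12}J^{\frac12}\geq\rho^{-n}I.
\end{equation}

\smallskip
\emph{Step 5: return to polynomials.} In the original coordinates, $\Phi\circ\Theta$ is holomorphic and bounded on $\D(0,2)$. Let $\Phi'$ be a Taylor polynomial at $0$ of $w\mapsto\Phi(\Theta(\delta^\eta w))$. Degree $O(1/\eta)$ suffices to make the error at most $\delta^{n+1}$ in $C^1(U)$. So $\Phi'(U)\subset\Phi(U)^{\delta^2}$. The errors in the derivatives lie in $G'$, so \eqref{XY} and \eqref{CB} give $X'\lesssim X$ and $Y'\lesssim Y$. At $0$ there is no error, so \eqref{I} gives $I'\gtrsim\delta^{2n\eta}\rho^{-n}I\geq\rho^{-3n}I$.
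\end{proof}

\begin{proof}[Proof of Proposition \ref{straighten}]
Start from $(\Phi,\delta^n\Id)$, for which $X\lesssim1$, and apply Lemma \ref{step} for as long as $m\geq1$. Every configuration satisfies $|\det A|\leq X$. So after $s$ steps, with parameters $T_1,\dots,T_s$,
$$
T_1\cdots T_s\leq C_s\delta^{-n^2},
$$
where $C_s$ does not depend on $\delta$. Each $T_i$ is at least $\delta^{-\eta}$. For small $\delta$, the process therefore stops in at most $n^2/\eta$ steps, and all degrees and constants remain bounded.

In total, the quotient has decreased by a factor $O((T_1\cdots T_s)^{6n/K})=O(\delta^{-6n^3/K})$ at most. The final configuration has $m=0$, and its set $z(U)$ lies in the original $z(U)^\delta$. By Lemma \ref{terminal},
$$
\scriptQ(\Phi,\delta^n\Id)\lesssim\delta^{-6n^3/K-n\eta K^n}\Lambda(\chi_{z(U)^\delta}).
$$
It remains to choose $K$ large and then $\eta$ small.
\end{proof}

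\section{Conclusion of the Proof}\label{S:Conclusion}

\begin{proof}[Proof of Theorem \ref{Alt}]
It suffices to prove the estimate with $Z^{5\delta}$ in place of $Z^\delta$. We may assume $Z\neq\emptyset$, so that $\Lambda(\chi_{Z^{5\delta}})\gtrsim\delta^n$. Since $Z$ is bounded and $p\leq q$, we may also assume that $f\geq0$ is supported in $[-1,1]^n$. Let
$$P_0:=\{(x,y):x-y\in Z,\ |y|\leq1\}.$$
We must bound $\iint_{P_0}g(x)f(y)\,dx\,dy$ when $g\geq0$ and $\norm f_p=\norm g_{q'}=1$. This is at most
$$
\delta^{2n}\sum_{Q\times Q'\in[P_0]}g_Qf_{Q'},
$$
where $g_Q$ and $f_{Q'}$ are averages over grid cubes. These averages are at most $\delta^{-n}$, and terms in which one of them is below $\delta^n$ contribute $O(\delta^n)$ in all. Sort the remaining terms into $O(\log^2\frac1\delta)$ families $\Omega$ by the dyadic sizes of $g_Q$ and $f_{Q'}$. By Chebyshev's inequality, each family contributes
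$$
\lesssim\frac{\delta^{2n}\#\Omega}{(\delta^n\#\pi_1\Omega)^a(\delta^n\#\pi_2\Omega)^b}.
$$
By Propositions \ref{refine} and \ref{cube}, this is $\lesssim\delta^{-2\epsilon}\scriptQ(\Phi,\delta^n\Id)$, where $\Phi$ has bounded degree and $\Phi(U)\subset P_0^{2\delta}$. Thus $z(U)\subset Z^{4\delta}$, and Proposition \ref{straighten} gives the bound $O(\delta^{-3\epsilon}\Lambda(\chi_{Z^{5\delta}}))$. Since $\epsilon$ is arbitrary, the proof is complete.
\end{proof}

Let $\mu_\delta:=\delta^{-n}\mu*\chi_{[-\delta,\delta]^n}$.

\begin{lemma}\label{thick}
Assume \eqref{exponents} and $\Lambda(\mu)<\infty$. Then $\norm{f*\mu_\delta}_q\lesssim\delta^{-\epsilon}\norm f_p$ for every $\epsilon>0$.
\end{lemma}

\begin{proof}
Let $0<\eta<\frac12$, and cut $[-1,1]^k$ into $O(\delta^{-k\eta})$ cubes $Q$ of side at most $\delta^\eta$. On each, $\gamma$ is within $\delta$ of a Taylor polynomial $\gamma_Q$ of bounded degree. Then
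$$
\mu_\delta(z)\leq\sum_Q\delta^{-n}|E_{Q,z}|,\qquad E_{Q,z}:=\{t\in Q:|\gamma_Q(t)-z|\leq2\delta\}.
$$
Fix $Q$. By Lemma \ref{volume}, the part of its summand where $v(E_{Q,z})<2\delta^{2n}$ is a bounded function of bounded support, to which Young's inequality applies. The rest is
$$
\lesssim\delta^{-2n\eta}\sum_\lambda\delta^{-n}\lambda\chi_{Z_\lambda},\qquad Z_\lambda:=\{z:\lambda\leq v(E_{Q,z})<2\lambda\},
$$
where $\lambda$ takes $O(\log\frac1\delta)$ dyadic values. Each $Z_\lambda$ is bounded and of bounded complexity, and $\mu_{4\delta}\geq(4\delta)^{-n}\lambda$ on $Z_\lambda^\delta$. By Minkowski's inequality,
$$
\delta^{-n}\lambda\,\Lambda(\chi_{Z_\lambda^\delta})\lesssim\Lambda(\mu_{4\delta})\lesssim\Lambda(\mu).
$$
Now apply Theorem \ref{Alt}, sum over $\lambda$ and $Q$, and take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Main} and \ref{Dual}]
By Section \ref{S:Necessary}, only the positive statements remain. By duality we may assume $q\leq p'$. We are given $0<\frac1p-\frac1q<\alpha(r)$, where either $r=q$, or $q=p'$ and $r=\infty$. By \eqref{trivial}, $p>1$.

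Move $(\frac1p,\frac1q)$ slightly away from $(\frac12,\frac12)$, along the line joining them, to a point $(\frac1{p_1},\frac1{q_1})$. The new exponents satisfy \eqref{exponents}. They also satisfy our strict inequality, by the continuity of $\alpha$ in the case $r=q$. So $\Lambda(\mu)<\infty$ for $(p_1,q_1)$.

We have $\alpha(\infty)>0$, and this forces $\gamma$ to be of finite type. Indeed, suppose that all derivatives of $\xi\cdot\gamma$ of positive order vanish at a point of $[-1,1]^k$, for some $\xi\neq0$. Then for every $l$, a translate of a parallelepiped of volume $O_l(\delta^l)$ has $\mu$-measure $\gtrsim\delta^k$, so that $\alpha(\infty)=0$. Finite type implies
$$
|\hat\mu(\xi)|\lesssim|\xi|^{-c}\qquad\text{for some }c\in(0,1],
$$
by a partition of unity and van der Corput's lemma on parallel lines \cite[Chapter VIII, \S3.2]{Ste}. The sharp cutoff is harmless, because each line meets $[-1,1]^k$ in an interval.

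Let $\phi\in C_c^\infty([-1,1]^n)$ have integral $1$, let $\phi_j:=2^{jn}\phi(2^j\cdot)$, and let $K_j:=\mu*(\phi_{j+1}-\phi_j)$. Convolution with $K_j$ has $L^2\rightarrow L^2$ norm $O(2^{-cj})$. Since $|K_j|\lesssim\mu_{2^{-j}}$, Lemma \ref{thick} shows that its $L^{p_1}\rightarrow L^{q_1}$ norm is $O(2^{\epsilon j})$ for every $\epsilon>0$. By interpolation, its $L^p\rightarrow L^q$ norm decays geometrically in $j$. As $\mu=\mu*\phi_0+\sum_{j\geq0}K_j$, the proof is complete.
\end{proof}

\section{Polygons and Scaling Symmetries}\label{S:Scaling}

\begin{proof}[Proof of Corollary \ref{Polygon}]
Since $\mu$ has bounded support, replacing $R$ by a parallelepiped comparable to its intersection with a fixed large cube changes $M_r(\mu,R)$ by a bounded factor. So only parallelepipeds in a fixed cube matter in the definition of $\alpha(r)$.

The sets below are definable in the o-minimal structure $\R_{\mathrm{an}}$, where the definition of $v$ and the proof of Lemma \ref{volume} apply unchanged. Let
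$$
m_R(z):=v(\{t\in[-1,1]^k:\gamma(t)\in z+R\}),\qquad w_R(\lambda):=v(\{m_R\geq\lambda\}),
$$
and let $H(R):=\sup_{\lambda>0}\lambda w_R(\lambda)^{1/r}$. Lemma \ref{volume} gives
$$
H(R)^r\leq\norm{\mu*\chi_R}_r^r\lesssim\sum_{\text{dyadic }\lambda\lesssim1}\lambda^{r(1-\eta)}w_R(\lambda)^{1-2\eta}\lesssim H(R)^{r(1-2\eta)}
$$
for every small $\eta>0$. Hence
$$
\alpha(r)+\tfrac1r=\liminf_{|R|\rightarrow0}\frac{\log H(R)}{\log|R|}=\inf_{(\xi,\zeta)\in\Gamma}\big(\xi+\tfrac\zeta r\big).
$$
Here $\Gamma\subset[0,\infty)^2$ is the set of limit points of $(\log\lambda,\log w_R(\lambda))/\log|R|$ as $|R|\rightarrow0$. Up to sign, it is a slice of the logarithmic limit set of the definable set $\{(|R|,\lambda,w_R(\lambda))\}\cap(0,\infty)^3$.

Alessandrini \cite{Ale} proved that the logarithmic limit set of any $\R_{\mathrm{an}}$-definable subset of $(0,\infty)^d$ is a finite union of polyhedral cones. So $\Gamma$ is a finite union of polyhedra in the quadrant. It does not depend on $r$, and the infimum is a minimum over finitely many vertices.
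\end{proof}

\begin{proof}[Proof of Corollary \ref{Scaling}]
Let $\scriptT_0$ be convolution with the part of $\mu$ in the statement. Its parameter domain is a finite union of boxes. By Theorem \ref{Main} applied to each box, $\scriptT_0$ is bounded on the set of exponents
$$\mathcal O:=\big\{0<\tfrac1p-\tfrac1q<\alpha_0(\min(q,p'))\big\},$$
which is open by Section \ref{S:Necessary}. Write $\scriptT=\sum_{j\geq0}\scriptT_j$, where $\scriptT_j$ is obtained by dilating the domain of $\scriptT_0$ with $\sigma=2^{-j}$. Changing variables,
$$
\norm{\scriptT_j}_{p\rightarrow q}=2^{-j\frac{d_h+1}{d_h}(\frac1q-\frac1p+\frac1{d_h+1})}\norm{\scriptT_0}_{p\rightarrow q}.
$$
Given a point of $\mathcal O$ on the scaling line, write it as the midpoint of two points of $\mathcal O$ on opposite sides of that line. Bound $\langle\scriptT_j\chi_E,\chi_F\rangle$ by the smaller of the two resulting estimates, and sum the two geometric series. This is Bourgain's interpolation argument, used in the same way in \cite{Sch}, and it gives rwt at the given point. Such points form an open subset of the scaling line and have $p<q$, so Marcinkiewicz interpolation along the line gives strong type.
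\end{proof}

\section{The Boundary}\label{S:Boundary}

We now prove Theorem \ref{Boundary}. Let $p=\frac{24}{13}$, $n=d+1$ with $d\in\{3,4\}$, and
$$
\varphi(t)=\psi(t_2-t_1^2,\dots,t_d-t_1^d).
$$
Let $\nu$ and $\nu_-$ be the images under $\psi$ of Lebesgue measure on $[-2,2]^{d-1}$ and on $[0,\frac12]^{d-1}$, respectively.

By Christ's theorem \cite{Chr}, convolution with $dt_1$ on a compact arc of $(t_1,\dots,t_1^d)$ maps $L^s(\R^d)$ to $L^{s'}(\R^d)$ when $0\leq\frac1s-\frac1{s'}<\frac2{d(d+1)}$. This includes $p\leq s\leq2$. Substitute $u_j=t_{j+1}-t_1^{j+1}$ in \eqref{intro}, and apply this estimate for each fixed $u$ and $x_n$. Minkowski's inequality gives
\begin{equation}\label{slice}
\norm{\scriptT f}_{s'}\lesssim\norm{\nu*\tilde f}_{L^{s'}(\R)},\qquad\tilde f(x_n):=\norm{f(\cdot,x_n)}_{L^s(\R^d)}.
\end{equation}
In the other direction, $\scriptT\chi_{[-2,2]^d\times E}(x)\geq\nu_-*\chi_E(x_n)$ for $x'\in[-1,1]^d$. So if $\scriptT$ is of rwt $(p,p')$, then
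\begin{equation}\label{oned}
\inf_F\ \nu_-*\chi_E\lesssim|E|^{\frac1{12}}\qquad\text{for }E,F\subset\R\text{ with }|E|\approx|F|.
\end{equation}

\subsection{The polynomial example}
Let $d=3$ and $\psi=(u_1u_2)^{12}$, and denote the resulting $\nu$ by $\nu_0$. It has compact support in $[0,\infty)$ and density
\begin{equation}\label{density}
O\big(\tau^{\frac1{12}-1}\log(2+\tfrac1\tau)\big).
\end{equation}
By \eqref{slice} and Young's inequality, $\scriptT$ maps $L^s$ to $L^{s'}$ for $p<s\leq2$. For small $h$, however,
\begin{equation}\label{log}
|\{u\in[0,\tfrac12]^2:(u_1u_2)^{12}\leq h\}|\gtrsim h^{\frac1{12}}\log\tfrac1h.
\end{equation}
So \eqref{oned} fails for $E=[-h,h]$ and $F=[0,h]$. This proves part (1).

\subsection{The smooth example}
Let $d=4$ and $\psi=(u_1u_2)^{12}+g(u_3)$. We choose $g$ to spread out the logarithm in \eqref{log}, so that it is detected by arithmetic progressions but not by intervals.

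Take a smooth $\zeta\geq0$, supported in $[\frac34,2]$ and equal to $1$ on $[1,\frac32]$, with $\sum_{i\in\Z}\zeta(2^iw)=1$ for $w>0$. Take a smooth $1$-periodic $\beta\geq0$ of mean $1$ which vanishes on $[0,\frac12]$. Define $g(0):=0$ and
$$
g'(w):=\sum_{i\geq-2}\zeta(2^i|w|)\big(h_i+H_i\beta(8^iw)\big),\qquad h_i:=e^{-8^{i/p}},\quad H_i:=e^{-2^{i/2}}.
$$
Since $h_i$ and $H_i$ decay faster than any power of $8^{-i}$, the function $g$ is $C^\infty$. It is increasing on $[-2,2]$.

\smallskip
\emph{The testing condition holds.} An interval in $[-2,2]$ of small length $\tau$ contains a subinterval of length $c\tau$ on which $\zeta(2^i|w|)\geq\frac14$, for some $i$ with $2^{-i}\gtrsim\tau$. If $c\tau\geq8^{-i}$, then $g$ increases there by at least $\frac14H_i8^{-i}$. Otherwise $8^i<1/(c\tau)$, and $g$ increases by at least $\frac14h_ic\tau$. Since $p<2$, in both cases the increase is at least $\exp(-C\tau^{-1/p})$.

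Let $\nu_1$ be the image under $g$ of Lebesgue measure on $[-2,2]$. We have shown that $\nu_1(I)\lesssim\log^{-p}(2+1/|I|)$ for every interval $I$. Interpolating between the $L^1$ and $L^\infty$ norms,
$$
\norm{\nu_1*\chi_I}_{p'}\lesssim\frac{|I|^{1/p'}}{\log(2+1/|I|)}.
$$
For $I=[-h,h]$, \eqref{density} gives
$$
\nu_0*\chi_I\lesssim\sum_{j\geq0}h(2^jh)^{\frac1{12}-1}\log\big(2+\tfrac1{2^jh}\big)\chi_{2^jI}.
$$
Since $\nu=\nu_0*\nu_1$, it follows that
$$
\norm{\nu*\chi_I}_{p'}\lesssim\sum_{j\geq0}h(2^jh)^{\frac1p-1}\lesssim|I|^{\frac1p}.
$$
Now let $R$ be a parallelepiped whose projection to the $x_n$-axis is $I$. By convexity, its horizontal slices have measure $O(|R|/|I|)$. So for $f=\chi_R$ and $s=p$ we have $\tilde f\lesssim(|R|/|I|)^{1/p}\chi_I$, and \eqref{slice} gives $\norm{\scriptT\chi_R}_{p'}\lesssim|R|^{1/p}$.

\smallskip
\emph{Restricted weak type fails.} Let $i$ be large, and put $h:=h_i$ and $J:=4^i/2$. On $[2^{-i},\frac32\cdot2^{-i}]$ the function $g'$ runs through exactly $J$ periods. For $0\leq j<J$, $g$ maps the first half of the $j$th period into $g(2^{-i})+j\sigma+[0,h]$, where $\sigma:=8^{-i}(h_i+H_i)\geq10h$. Let
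$$
E:=\bigcup_{|j|\leq J}\big(j\sigma+[-2h,2h]\big),\qquad F:=\bigcup_{0\leq j<J}\big(g(2^{-i})+j\sigma+[0,h]\big).
$$
Then $|E|\approx|F|\approx4^ih$. If $x_n\in F$, $(u_1u_2)^{12}\leq h$, and $u_3$ lies in one of these half periods, then $x_n-\psi(u)\in E$. So by \eqref{log},
$$
\inf_F\ \nu_-*\chi_E\gtrsim2^{-i}h^{\frac1{12}}8^{\frac ip}=2^{\frac{5i}8}h^{\frac1{12}}.
$$
But $|E|^{1/12}\approx2^{i/6}h^{1/12}$, so \eqref{oned} fails as $i\rightarrow\infty$. This proves part (2). \qed

\end{document}
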